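\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\proof}{\noindent{\bf Proof\,:}\quad}
\newcommand{\proofof}[1]{\noindent{\bf Proof of #1\,:}\quad}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\title{On group bases in integral group rings\\ of locally nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $G$ be a locally nilpotent group and let $H$ be a group with $\Z H\cong\Z G$. It is shown that $H\cong G$ if $G$ is countable. In particular, the isomorphism problem has a positive answer for all countable nilpotent groups, of any class and with arbitrary torsion. In any cardinality $G$ and $H$ are linked by a back-and-forth system, so they have the same finitely generated subgroups and the same laws. The main tool is an extension of Weiss's rigidity theorem to groups of units which are finite only modulo the centre.
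\end{abstract}\vspace{5mm}

\noindent{\large\bf Introduction.}\quad One of the oldest reasons for studying the powers $I^n(G)$ of the augmentation ideal of $\Z G$ is the hope of recovering the group $G$ from the ring. Higman \cite{Hi} did this for finite abelian groups. Whitcomb \cite{Wh} did it for finite metabelian groups, using the isomorphism $\Z G\,I(N)/I(G)I(N)\cong N/[N,N]$. The left-hand side is the first of the Fox quotients $I^{n-1}(G)I(N)/I^n(G)I(N)$, which Hartl \cite{Ha} computed for semidirect products in low degrees, and in all degrees under torsion-freeness assumptions. Such computations become involved as soon as torsion is present. Moreover, the filtration does not even cut out the lower central series of $G$, as was shown by Rips \cite{Ri} and, at every prime, by Bartholdi and Mikhailov \cite{BM}.

For finite nilpotent groups the implication $\Z G\cong\Z H\Rightarrow G\cong H$ was proved by $p$-adic methods, by Roggenkamp and Scott \cite{RS} and by Weiss \cite{We}. For finite solvable groups it is false, by Hertweck's example \cite{He}. For infinite nilpotent groups the problem goes back to Sehgal, and much less is known. Torsion-free groups are covered by Higman's theorem on trivial units. R\"ohl showed that $H$ is nilpotent if $G$ is, and treated circle groups of nilpotent rings; see Furukawa \cite{Fu} for this and related results. Finitely generated groups of class two were settled by Ritter and Sehgal \cite{RiS} and by Jespers and Juriaans \cite{JJ}. The latter authors also obtained partial results on the invariance of the class, and related this question to the dimension subgroup problem. The passage from finite to infinite groups is not a formality: Whitcomb's theorem fails for polycyclic metabelian groups, see Remark \ref{limits}.

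In this paper we prove that \emph{every countable locally nilpotent group is determined by its integral group ring}. More precisely, for a locally nilpotent group $G$ of any cardinality and a group basis $H$ of $\Z G$, we attach to each finitely generated subgroup of $H$ a distinguished conjugacy class of embeddings into $G$. These classes are compatible with restriction and inversion, see section 2. For uncountable groups this gives an isomorphism in several cases, but we do not settle the uncountable case in general.

Two obstacles have to be overcome. First, $H$ is usually not conjugate to $G$ in any completion of $\Z G$, since elements of infinite order can be twisted by central units. We remove such twists by means of a natural retraction, which is Whitcomb's map corrected by the integral logarithm of Oliver and Taylor \cite{Ol}. Secondly, the inclusions $\Z G_1\subset\Z H_1\subset\Z G_2\subset\cdots$ between group rings of finitely generated subgroups need never close up. So one must understand subgroups of units which are neither finite nor a basis. We show that their twists are confined to a finite normal subgroup of $G$, and that they then obey a version of Weiss's theorem, see section 3. The latter is obtained by applying Weiss's criterion to an endomorphism ring on which the twist cancels, in the spirit of Puig's work on Morita equivalences \cite{Pu}.

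Section 1 collects the constructions, and sections 2 and 3 state the results, whose proofs occupy sections 4 and 5.

\section{Preliminary constructions and results}

For a commutative ring $R$ we write $\epsilon$ for the augmentation of $RG$ and $V(RG)$ for the group of units of augmentation $1$. The sum of the elements of a finite subgroup $N$ is $\widehat N$, and $Z(-)$ denotes the centre. If $X$ is a finite nilpotent group, then $X=X_p\times X_{p'}$ with $X_p$ its Sylow $p$-subgroup. We abbreviate ``finitely generated'' to f.g.

For a prime $p$ let $k$ be the algebraic closure of $\mathbb F_p$, let $\cO$ be its ring of Witt vectors and $\varphi$ the Frobenius automorphism of $\cO$. If $P$ is a finite $p$-group, then $\cO P$ is a complete local ring, and its elements of augmentation $1$ are units. The group $V(\cO P)$ is residually nilpotent, and $u^{p^n}\to1$ for each of its elements $u$. In particular, $u$ lies in the closure of $\langle u^l\rangle$ whenever $l$ is prime to $p$.

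A \emph{group basis} of $\Z G$ is a subgroup of $V(\Z G)$ which is a $\Z$-basis. If $\Z H\cong \Z G$, then $h\mapsto\epsilon(h)^{-1}h$ identifies $H$ with a group basis of $\Z G$.

\begin{conv}\rm Throughout, $G$ is a locally nilpotent group with torsion subgroup $T$, and $H$ is a group basis of $\Z G$. We put $Q=G/T$ and let $\pi\colon\Z G\to\Z Q$ be the projection. The letters $G_0,G_1,G_2$ denote f.g.\ subgroups of $G$, and $T_i=T\cap G_i$.
\end{conv}

Recall that $T_i$ is finite and that $G_i/(T_i)_{p'}$ is residually a finite $p$-group.

\begin{lem}\label{basics}
{\rm(a)} The group $H$ is locally nilpotent, $\pi(H)=Q$, and the kernel of $\pi|_H$ is the torsion subgroup of $H$. An element of $H\cap\Z G_0$ of order $p$ has image $\ne1$ in $\Z P$ for some finite $p$-quotient $P$ of $G_0$.

{\rm(b)} There is an inclusion preserving bijection $N\mapsto N^H$ from the finite normal subgroups of $G$ to those of $H$ such that $\widehat{N^H}=\widehat N$.
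\end{lem}

\proof (a) The group $Q$ is orderable, so $V(\Z Q)=Q$. As $H$ spans $\Z G$, we get $\pi(H)=Q$. Let $S\le H$ be contained in $\Z G_0$, let $N$ be a finite normal subgroup of $G_0$, and let $F$ be the kernel of $S\to V(\Z[G_0/N])$. Then $f\widehat N=\widehat N$ for $f\in F$. So the coefficients of $\widehat N$ in the basis $H$ are constant on the cosets $Fh$, and $F$ is finite of order dividing $\epsilon(\widehat N)=|N|$.

Taking $N=T_0$ shows that $S$ is finite-by-nilpotent and identifies the torsion subgroup of $H$. Taking $N=(T_0)_{p'}$ gives the assertion on elements of order $p$. It follows that the intersection of the lower central series of $S$ has no element of prime order. As this series becomes finite, $S$ is nilpotent.

(b) This is classical \cite[Ch.~III]{Se}; we recall the argument. Write $\widehat N=\sum a_hh$. A torsion element $\neq 1$ of $V(\Z H)$ has coefficient $0$ at $1$ \cite[Ch.~II]{Se}, so $a_1=1$. The central idempotent $e=\widehat N/|N|$ of $\C H$ is self-adjoint. Comparing coefficients of $1$ in $ee^*=e$ gives $\sum a_h^2=|N|=\sum a_h$. Thus $\widehat N$ is the sum of a normal subset of $H$, which is a subgroup because $\widehat N^2=|N|\widehat N$. The construction is symmetric in $G$ and $H$, and $N\le L$ is equivalent to $\widehat N\widehat L=|N|\widehat L$.\fin

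So the roles of $G$ and $H$ are symmetric. Next we complete with respect to the powers of the augmentation ideal, one f.g.\ subgroup at a time:
\[ \Lambda_p(G_1)=\varprojlim_n\ \cO G_1/(p,I(G_1))^n=\varprojlim_P\ \cO P,\qquad \Lambda_p=\varinjlim_{G_1}\Lambda_p(G_1). \]
Here $P$ runs through the finite $p$-quotients of $G_1$. Each $\Z G_1$ is contained in $\Z H_1$ for some f.g.\ $H_1\le H$, and conversely. Hence $\Lambda_p$ does not change when $G$ is replaced by $H$. Elements of $\cO G$ and their images in $\Lambda_p$ are denoted by the same letters.

We use the following two theorems. The first is due to Weiss \cite{We}; for our coefficient ring see \cite[Theorem 1.2]{MSZ}. Lattices have finite rank.

\begin{thm}\label{weiss}
{\rm(a)} Let $E_0$ be a normal subgroup of a finite $p$-group $E$ and let $X$ be an $\cO E$-lattice. If $X$ is free over $\cO E_0$ and $X^{E_0}$ is a permutation lattice for $E$, then so is $X$.

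{\rm(b)} If $P$ is a finite $p$-group, then every finite subgroup $F$ of $V(\cO P)$ is conjugate in $V(\cO P)$ to a subgroup of $P$.
\end{thm}

Part (b) follows from part (a), applied to $X=\cO P$, $E=F\times P$ and $E_0=P$. The second theorem is Puig's form of Green's indecomposability theorem \cite[Theorem 23.1]{Th}. It requires $k$ to be algebraically closed.

\begin{thm}\label{green}
Let a finite $p$-group $\Gamma$ act on an $\cO$-algebra $X$ of finite rank, and let $D\le\Gamma$. Suppose that $1$ is a primitive idempotent of $X^\Gamma$ and lies in the image of the relative trace ${\rm Tr}_D^\Gamma\colon X^D\to X^\Gamma$. Then there is an idempotent $i\in X^D$ whose translates ${}^\gamma i$, $\gamma\in\Gamma/D$, are orthogonal and have sum $1$.
\end{thm}

The next lemma is a form of Coleman's argument \cite{Co}.

\begin{lem}\label{coleman}
Let $N$ be a normal subgroup of a finite $p$-group $P$. Suppose that two homomorphisms $\sigma,\sigma'\colon S\to P\cdot V(\cO N)$ are conjugate by $m\in V(\cO P)$. Then they are conjugate by an element of $xV(\cO N)$, for some $x$ in the support of $m$.
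\end{lem}

\proof The group $S$ acts on $\cO P$ by $y\mapsto\sigma(s)y\sigma'(s)^{-1}$, fixing $m$ and preserving $\epsilon$. It permutes the summands $x\,\cO N$ through a $p$-group. The augmentations of the components of $m$ are constant on orbits and have sum $1$. So some component is fixed and has invertible augmentation. Divide it by this augmentation.\fin

For $N=1$ we see that homomorphisms into $P$ which are conjugate by a unit $m$ are conjugate by an element of the support of $m$. In particular,
\begin{equation}\label{normalizer}
\mbox{a unit in $V(\cO P)$ which normalizes $P$ lies in $P\cdot Z(\cO P)$.}
\end{equation}

We now construct the retraction mentioned in the introduction. Its naturality is the point.

\begin{prop}\label{retraction}
For the finite abelian $p$-groups $A$ there are homomorphisms $r_A\colon V(kA)\to A$ which are the identity on $A$ and commute with all injective homomorphisms $A\to A'$.
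\end{prop}

\proof Fix, once and for all, a $\Z_p$-linear map $\lambda\colon\cO\to\Z_p$ with $\lambda(1)=1$. It is obtained by lifting an $\mathbb F_p$-basis of $k$ which contains $1$ to a topological basis of $\cO$. Let $I$ be the augmentation ideal of $\cO A$, and let $\Phi$ be the ring endomorphism $\alpha a\mapsto\varphi(\alpha)a^p$, where $\alpha\in\cO$, $a\in A$. Define homomorphisms $w,f$ from the additive group of $\cO A$ to $A$ by
\[ w(\alpha a)=a^{\lambda(\alpha)},\qquad f(\alpha a)=a^{\lambda(\alpha+\varphi\alpha+\cdots+\varphi^{\nu-1}\alpha)}\quad\mbox{if $a$ has order $p^\nu$.} \]
Then $w(I^2)=1$, so $w$ is multiplicative on $V(\cO A)=1+I$. Checking on the elements $\alpha a$ we also find
\begin{equation}\label{fw} f(py-\Phi y)=w(y)^p\qquad\mbox{for all $y\in\cO A$.} \end{equation}
For $u\in1+I$ we have $u^p\equiv\Phi u$ modulo $p$. Hence
\[ \ell(u)=\log u-\tfrac1p\,\Phi\log u=\tfrac1p\log(u^p/\Phi u) \]
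lies in $\cO A$. This is the integral logarithm \cite[Ch.~6]{Ol}. It is a homomorphism and vanishes on $A$. So $u\mapsto w(u)f(\ell(u))^{-1}$ is a homomorphism $1+I\to A$ which is the identity on $A$.

Let $u=1+px$ with $x\in I$. Then $\log u=py$ with $y\in x+I^2$, since $p^{n-1}/n\in\Z_p$ for $n\geq 1$. By (\ref{fw}), $f(\ell(u))=w(y)^p=w(x)^p=w(u)$. Thus our map factors through $(1+I)/(1+pI)=V(kA)$. It is natural because injective homomorphisms preserve the orders of elements.\fin

For a finite $p$-group $N$ put $U(N)=V(\cO N)\cap Z(\cO N)$. Deleting the non-central elements of $N$ and reducing modulo $p$ is a ring homomorphism $Z(\cO N)\to kZ(N)$, the Brauer homomorphism. Composing it with $r_{Z(N)}$ we get a retraction
\[ \rho_N\colon U(N)\longrightarrow Z(N),\qquad\mbox{with kernel }\ \cK(N), \]
which commutes with isomorphisms of groups. So if $N$ is normal in a group $E$, then
\[ W(E,N):=E\cdot U(N)=E\ltimes\cK(N) \]
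is a subgroup of $V(\cO E)$. The \emph{group part} of a homomorphism $S\to W(E,N)$ is its composite with the projection onto $E$.

\begin{lem}\label{stable}
Let $N\le L\le L'$ be finite $p$-groups with $N$ normal in $L'$, and suppose that $L$ and $L'$ induce the same automorphisms of $N$. Then $\cO N\cap U(L)=\cO N\cap U(L')$. On this group $\rho_L$ and $\rho_{L'}$ agree and take values in $N$.
\end{lem}

\proof The first claim is clear. Both Brauer homomorphisms restrict to the same map into $kA$, where $A=N\cap Z(L)=N\cap Z(L')$. Now use the naturality of $r$.\fin

Finally, let $\cK_p(G)$ be the group of those elements which lie in $\cK(L)$ for all sufficiently large finite normal $p$-subgroups $L$ of $G$. It is normalized by $G$.

\section{Group bases of locally nilpotent groups}

All proofs for this section are given in section 4.

\begin{defn}\rm
Let $S$ be a f.g.\ subgroup of $H$. A homomorphism $\psi\colon S\to G$ is \emph{admissible} if

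(i) $\pi\psi$ is conjugate in $Q$ to $\pi|_S$, and

(ii) for each prime $p$ there is a unit $m$ of $\Lambda_p$ such that $m^{-1}sm\in\psi(s)\,\cK_p(G)$ in $\Lambda_p$, for all $s\in S$.

\noindent Admissible homomorphisms from f.g.\ subgroups of $G$ to $H$ are defined symmetrically.
\end{defn}

Restrictions and conjugates of admissible homomorphisms are admissible. The following result replaces, for infinite groups, the conjugacy theorem of Roggenkamp and Scott.

\begin{thm}\label{admissible}
Let $G$ be a locally nilpotent group, $H$ a group basis of $\Z G$ and $S$ a f.g.\ subgroup of $H$.

{\rm(a)} There is an admissible homomorphism $S\to G$.

{\rm(b)} Any two admissible homomorphisms $S\to G$ are conjugate in $G$.

{\rm(c)} Every admissible $\psi\colon S\to G$ is injective, and $\psi^{-1}\colon\psi(S)\to H$ is admissible.
\end{thm}

A \emph{back-and-forth system} between two groups is a non-empty set of isomorphisms between subgroups, such that each member extends within the set to one with any prescribed element in its domain, and to one with any prescribed element in its image. Our main result is the following.

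\begin{thm}\label{main}
Let $G$ be a locally nilpotent group and let $H$ be a group with $\Z H\cong\Z G$. Then there is a back-and-forth system between $H$ and $G$. If $G$ is countable, then $H\cong G$.
\end{thm}

\begin{cor}\label{laws}
For a locally nilpotent group $G$ of any cardinality, the ring $\Z G$ determines the isomorphism types of the f.g.\ subgroups of $G$. Hence it determines all laws of $G$, in particular the nilpotency class and the derived length. It also determines the first order theory of $G$, and even its $L_{\infty\omega}$-theory.
\end{cor}

\begin{cor}\label{uncountable}
A locally nilpotent group $G$ of any cardinality is determined by $\Z G$ in each of the following cases:

{\rm(a)} its torsion subgroup is finite;

{\rm(b)} all its conjugacy classes are finite;

{\rm(c)} its centre is the centralizer of a finite subset, as is the case for linear groups.
\end{cor}

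\begin{rem}\label{limits}\rm
The factor $\cK_p(G)$ in the definition cannot be omitted. Let $A$ be cyclic of order $5$ and let $u\in V(\Z A)$ have infinite order. Then $A\times\langle tu\rangle$ is a group basis of the commutative ring $\Z[A\times\langle t\rangle]$, and $tu$ is not equal to a group element in $\Lambda_5$.

Nor can ``nilpotent'' be replaced by ``metabelian''. Hertweck \cite{He} found a finite metabelian group $X$ with a unit $u\in V(\Z X)$ which induces a non-inner automorphism of $X$. As observed by Mazur \cite{Ma}, for such a unit $\langle X,tu\rangle$ is a group basis of $\Z[X\times\langle t\rangle]$ which is not isomorphic to $X\times\langle t\rangle$.
\end{rem}

\section{Groups of units which are finite modulo the centre}

Theorem \ref{admissible} rests on three results, which are proved in section 5. In the first two, $N$ is a normal subgroup of a finite $p$-group $P$. For $N=1$ the first one is Theorem \ref{weiss}(b).

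\begin{thm}\label{twisted}
Let $\Sigma$ be a subgroup of $V(\cO P)$. Suppose that

{\rm(i)} $\Sigma_0=\Sigma\cap Z(\cO P)\cap\cO N$ has finite index in $\Sigma$, and

{\rm(ii)} $\Sigma$ has a finite normal subgroup $N'$ with $\widehat{N'}=\widehat N$.

\noindent Then $\Sigma$ is conjugate in $V(\cO P)$ to a subgroup of $W(P,N)=P\ltimes\cK(N)$.
\end{thm}

This normal form is as unique as it can be.

\begin{prop}\label{control}
{\rm(a)} Every finite subgroup of $W(P,N)$ is conjugate to a subgroup of $P$ by an element of $\cK(N)$.

{\rm(b)} Two homomorphisms $S\to W(P,N)$ which are conjugate in $V(\cO P)$ are conjugate in $W(P,N)$. In particular their group parts are conjugate in $P$.
\end{prop}

The third result provides hypothesis (i) of Theorem \ref{twisted}. Its point is that the support is bounded in terms of $G_0$ alone, however large $G_1$ may be.

\begin{prop}\label{powers}
Let $G_0\le G_1\le G_2\le G$ and $H_1\le H$ be f.g.\ subgroups with $\Z G_1\subset\Z H_1\subset\Z G_2$, and let $s\in H\cap\Z G_0$. Let bars denote images under a homomorphism of $G_2$ onto a finite group. Then some positive power of $\bar s$ lies in $\Z\bar T_0$ and is central in $\Z\bar G_1$.
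\end{prop}

\section{Proofs for section 2}

\proofof{Theorem \ref{admissible}(b)} Let $\psi,\psi'\colon S\to G$ be admissible. After a conjugation we may assume that $\pi\psi=\pi\psi'$. Choose $G_1$ containing both images, and generators $s_1,\dots,s_n$ of $S$.

For each of the finitely many primes $p$ dividing $|T_1|$, condition (ii) for $\psi$, $\psi'$ and the $s_i$ involves finitely many elements of $\cK_p(G)$. They all lie in $\cK(L)$ for one finite normal $p$-subgroup $L$ of $G$. Choose $G_2\ge G_1$ which contains these groups $L$, and such that the corresponding equations hold in the rings $\Lambda_p(G_2)$.

Let $P$ be a finite $p$-quotient of $G_2$. If $p$ does not divide $|T_1|$, then $\psi$ and $\psi'$ agree in $P$. If $p$ divides $|T_1|$ and $P$ is so large that $L$ embeds in it, then the natural map $S\to V(\cO P)$ is conjugate to two homomorphisms into $W(P,L)$, with group parts induced by $\psi$ and $\psi'$. By Proposition \ref{control}(b), these group parts are conjugate in $P$. As $G_2$ is nilpotent, it follows that $\psi$ and $\psi'$ are conjugate in every finite quotient of $G_2$.

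Let $D$ be the diagonal subgroup of $G_2^{\,n+1}$. We have shown that the element $(1,\psi's_1,\dots,\psi's_n)$ lies in the profinite closure of $D(1,\psi s_1,\dots,\psi s_n)D$. Double cosets in polycyclic groups are closed, by Lennox and Wilson \cite{LW}. So $\psi$ and $\psi'$ are conjugate in $G_2$.\fin

\proofof{Theorem \ref{admissible}(a) and (c)} We construct a f.g.\ subgroup $S'\ge S$ of $H$ and an injective admissible $\psi\colon S'\to G$ whose inverse is admissible. This proves (a). It also proves (c), because by (b) every admissible map on $S$ is a conjugate of $\psi|_S$, and a conjugation in $G$ can be absorbed in the units $m$.\medskip

\noindent{\bf Step 1: choice of subgroups.} Choose $G_0$ with $S\subset\Z G_0$, and put
\[ N=\bigcap_{g\in G}g^{-1}T_0g. \]
This is a finite normal subgroup of $G$. The groups ${\rm Aut}(N)$ and ${\rm Aut}(N^H)$ are finite. So there is a finite normal subgroup $L\ge N$ of $G$ such that $L\,C_G(N)$ contains all finite normal subgroups of $G$, and $L^HC_H(N^H)$ contains all finite normal subgroups of $H$. By Lemma \ref{stable}, for each prime $p$,
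\begin{equation}\label{large}
\cO N_p\cap\cK(L_p)\subset\cK_p(G),\qquad \cO N_p^H\cap\cK(L_p^H)\subset\cK_p(H).
\end{equation}
Put $S'=SL^H$. Choose $G_1\ge G_0L$ such that $S'\subset\Z G_1$, and such that $N$ is already the intersection of the $G_1$-conjugates of $T_0$. Then choose f.g.\ subgroups $H_1$ and $G_2$ with $\Z G_1\subset\Z H_1\subset\Z G_2$.

In Steps 2 and 3 we fix a prime $p$ and put $E=G_1/(T_1)_{p'}$. A homomorphism from $S'$ to $E$ or to $G_1$ is said to be \emph{over $Q$} if it induces $\pi|_{S'}$ modulo torsion. There are only finitely many such homomorphisms.\medskip

\noindent{\bf Step 2: a normal form in $\Lambda_p(G_2)$.} Choose a cofinal sequence $\cdots\to R_2\to R_1$ of finite $p$-quotients of $G_2$, in all of which $(T_1)_p$ embeds. Let $P_j\le R_j$ be the image of $G_1$, and let $\sigma_j\colon S'\to V(\cO P_j)$ be the natural map.

We check the hypotheses of Theorem \ref{twisted} for $\Sigma=\sigma_j(S')$ and the normal subgroup $N_p$ of $P_j$. Let $s\in S$. By Proposition \ref{powers}, some power of $\sigma_j(s)$ is central in $\Z P_j$ and is supported on $(T_0)_p$. Its support is invariant under conjugation by $G_1$, so it lies in $N_p$. Thus the nilpotent group $\Sigma/\Sigma_0$ is generated by finitely many elements of finite order, and is finite. Next, $\sigma_j$ maps the sum of the elements of $N_p^H$ to $\widehat{N_p}$, which is not divisible by $p$. So $\sigma_j$ is injective on $N_p^H$, and $N'=\sigma_j(N_p^H)$ satisfies (ii).

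Hence $\sigma_j$ is conjugate to a homomorphism $\tau_j\colon S'\to W(P_j,N_p)$. Modulo $(T_1)_p$, the map $\tau_j$ reduces to its group part and $\sigma_j$ reduces to the map induced by $\pi$. By Lemma \ref{coleman} these two maps are conjugate in $P_j/(T_1)_p$, so we may assume that they are equal. Now $E$ is the fibre product of $P_j$ and $G_1/T_1$ over $P_j/(T_1)_p$. Therefore $\tau_j$ lifts to a homomorphism
\[ \tau_j\colon S'\longrightarrow W(E,N_p)=E\ltimes\cK(N_p) \]
whose group part is over $Q$.

By Proposition \ref{control}(b), the images of $\tau_j$ and $\tau_1$ in $W(P_1,N_p)$ are conjugate in that group. Conjugating $\tau_j$ by an element of $\cK(N_p)$ does not change its group part. After such a conjugation, the $\cK(N_p)$-component of $\tau_j$ is a $P_1$-conjugate of that of $\tau_1$. This leaves finitely many possibilities for $\tau_j$. So one homomorphism $\tau$ occurs for infinitely many $j$, and its image in $V(\cO R_j)$ is conjugate to $\sigma_j$ for all $j$.

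The solutions $m\in\cO R_j$ of the linear equations $\epsilon(m)=1$ and $\sigma_j(s)m=m\tau(s)$, $s\in S'$, form a coset of a submodule of $\cO R_j$. Finitely generated $\cO$-modules are linearly compact, so the inverse limit of these cosets is non-empty. We obtain a unit $m\in\Lambda_p(G_2)$ with
\begin{equation}\label{normalform} m^{-1}sm=\tau(s)\qquad\mbox{for all $s\in S'$.} \end{equation}

\noindent{\bf Step 3: normalization of the twist.} Let $F$ be the torsion subgroup of $S'$. Then $\tau(F)$ is a finite subgroup of $W((T_1)_p,N_p)$. By Proposition \ref{control}(a), after multiplying $m$ by an element of $\cK(N_p)$ we may assume that $\tau(F)\subset(T_1)_p$. Since $\widehat{L_p}$ is central, (\ref{normalform}) gives
\[ \sum_{f\in L_p^H}\tau(f)=m^{-1}\widehat{L_p}\,m=\widehat{L_p}. \]
So $\tau$ maps $L_p^H$ isomorphically onto $L_p$. In the same way it maps $N_p^H$ onto $N_p$.

Write $\tau(s)=g_sc_s$ with $g_s\in E$ and $c_s\in\cK(N_p)$. Both $\tau(s)$ and $g_s$ normalize $L_p$, hence so does $c_s$. The commutators of $c_s$ with elements of $L_p$ lie in $L_p\cap\cK(N_p)=1$. Thus $c_s\in U(L_p)$, and $\tau$ takes values in $W(E,L_p)$. Decompose $\tau$ again in this group:
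\[ \tau(s)=\psi_p(s)\,d_s,\qquad\psi_p(s)\in E,\quad d_s\in\cK(L_p). \]
By Lemma \ref{stable}, $\psi_p(s)=g_s\,\rho_{L_p}(c_s)$ lies in $g_sN_p$. So $\psi_p$ is a homomorphism over $Q$, it agrees with $\tau$ on $F$, and
\begin{equation}\label{twist} m^{-1}sm=\psi_p(s)\,d_s\qquad\mbox{with }\ d_s\in\cO N_p\cap\cK(L_p). \end{equation}

\noindent{\bf Step 4: assembling the primes.} The group $G_1$ is the fibre product, over $G_1/T_1$, of the groups $G_1/(T_1)_{p'}$ for the primes $p$ dividing $|T_1|$. For all other primes $\psi_p=\pi$. So there is a homomorphism $\psi\colon S'\to G_1$ over $Q$ which induces every $\psi_p$. It is admissible by (\ref{large}) and (\ref{twist}).

The kernel of $\psi$ lies in $F$. If $f\in F$ has order $p$, then $f\ne1$ in $\Lambda_p(G_2)$ by Lemma \ref{basics}(a), and $\psi_p(f)=m^{-1}fm$. Hence $\psi$ is injective.

Finally, for each $p$ the map $x\mapsto mxm^{-1}$ restricts to a group isomorphism $L_p\to L_p^H$ which takes $N_p$ to $N_p^H$. So it takes $d_s$ to an element $d_s'$ of $\cO N_p^H\cap\cK(L_p^H)$, and $d'_s\in\cK_p(H)$ by (\ref{large}). Equation (\ref{twist}) now reads $m\,\psi(s)\,m^{-1}=s\,(d_s')^{-1}$ in $\Lambda_p$. Thus $\psi^{-1}$ is admissible.\fin

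\proofof{Theorem \ref{main}} Identify $H$ with a group basis. We claim that the admissible homomorphisms form a back-and-forth system. Let $\psi\colon S\to G$ be admissible and let $h\in H$. By Theorem \ref{admissible}(a) there is an admissible map on $\langle S,h\rangle$, and by (b) one of its conjugates extends $\psi$. By (c) the same argument applies to $\psi^{-1}$, with $G$ and $H$ exchanged. This proves the claim.

If $G$ is countable, then so is $H$. Enumerate both groups and extend alternately the domain and the image. The union of the resulting chain of maps is an isomorphism $H\to G$.\fin

\proofof{Corollary \ref{laws}} The assertion on f.g.\ subgroups is immediate, and laws are checked on such subgroups. Structures linked by a back-and-forth system have the same $L_{\infty\omega}$-theory, by Karp's theorem \cite{Ka}.\fin

\proofof{Corollary \ref{uncountable}} (a) For each $S$, the admissible $\psi\colon S\to G$ with $\pi\psi=\pi|_S$ form a finite non-empty set. An element of the inverse limit of these sets is an embedding $H\to G$ inducing the identity of $Q$. It is onto, since the two torsion subgroups have the same finite order by Theorem \ref{main}.

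(b) Here the set of all admissible maps on $S$ is finite. So there is an embedding $\psi\colon H\to G$ whose restrictions to f.g.\ subgroups are admissible. Each element of $G$ lies in a f.g.\ normal subgroup $G_1$, and $G_1$ is the image of an admissible map defined on some $S$. By Theorem \ref{admissible}(b), $\psi(S)=G_1$. So $\psi$ is onto.

(c) Choose an admissible $\psi$ whose image has centralizer $Z(G)$. By Theorem \ref{admissible}(b), its admissible extension to any larger f.g.\ subgroup is unique. The union of these extensions is an isomorphism.\fin

\section{Proofs for section 3}

\proofof{Theorem \ref{twisted}} The closed central subgroup $V(\cO N)\cap Z(\cO P)$ of $V(\cO P)$ contains $u$ whenever it contains $u^l$ with $l$ prime to $p$. So $\Sigma/\Sigma_0$ is a finite $p$-group, and so is
\[ \Gamma=\Sigma/\Sigma_0\times P/N. \]
Let $M=\cO P$, on which $(s,g)\in\Sigma\times P$ acts by $y\mapsto syg^{-1}$. Let $X$ be the algebra of endomorphisms of $M$ as a right $\cO N$-module. The group $\Sigma\times P$ acts on $X$ by conjugation. The subgroups $N$ and $\Sigma_0$ act on $M$ as right multiplications by elements of $\cO N$; for $\Sigma_0$ this is because it is central. Hence they act trivially on $X$, and \emph{the finite group $\Gamma$ acts on $X$}, although it need not act on $M$.

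The group $N'$ acts on $X$ in a second way, by composing an endomorphism with left multiplication. The two actions combine to an action of the finite $p$-group $N'\rtimes\Gamma$. We apply Theorem \ref{weiss}(a) to this action.

By Theorem \ref{weiss}(b), $M$ is a free left $\cO N'$-module. As $M$ is also free on the right over $\cO N$, the $\cO N'$-module $X$ is a direct sum of copies of $M$, and hence is free. Moreover $M^{N'}=\widehat{N'}M=\widehat NM$, which is isomorphic to $\bar M=\cO[P/N]$ as a $\Sigma\times P$-module. Therefore, as $\Gamma$-modules,
\[ X^{N'}={\rm Hom}_{\cO N}(M,\widehat NM)\cong{\rm End}_{\cO}(\bar M). \]
The image of $\Sigma$ in $V(\cO[P/N])$ is finite, because $\Sigma_0$ maps to $1$. By Theorem \ref{weiss}(b), $\bar M\cong\cO[\Gamma/D]$, where $D$ is the graph of a homomorphism $\Sigma/\Sigma_0\to P/N$. So $X^{N'}\cong\cO[\Gamma/D\times\Gamma/D]$ is a permutation lattice. By Theorem \ref{weiss}(a), $X$ has a basis $Y$ which is permuted by $N'\rtimes\Gamma$.

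The $N'$-orbit sums in $Y$ form a permutation basis of $X^{N'}$. For a $p$-group, the number of fixed points in a permutation basis depends only on the lattice, being the dimension of its Brauer quotient. So a subgroup of $\Gamma$ which fixes an element of $Y$ also has a fixed point in $\Gamma/D\times\Gamma/D$, and hence is conjugate to a subgroup of $D$. Since $X^\Gamma$ is spanned by the $\Gamma$-orbit sums in $Y$, we conclude that
\[ X^\Gamma={\rm Tr}_D^\Gamma(X^D). \]

The ring $X^\Gamma$ is contained in ${\rm End}_{\cO P}(M)\cong\cO P$, so $1$ is primitive in it. Let $i\in X^D$ be the idempotent given by Theorem \ref{green}, and let $M_0=i(M)$. As $1\times P/N$ is a transversal of $D$ in $\Gamma$, we have
\[ M=\bigoplus_{g\in P/N}M_0\,g. \]
Thus $M_0$ is a projective right module over the local ring $\cO N$, of $\cO$-rank $|N|$. So $M_0=m\,\cO N$ for some $m$. Then $m\,\cO P=M$, so $m$ is a unit, and we may assume that $\epsilon(m)=1$. For $s\in\Sigma$ choose $g_s\in P$ such that $(s,g_s)$ maps into $D$. The invariance of $i$ means that $sM_0=M_0\,g_s$, that is,
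\[ m^{-1}sm\in V(\cO N)\,g_s. \]

If $s\in N'$, then $s\widehat N=\widehat N$, so $s$ maps to $1$ in $\cO[P/N]$ and $g_s\in N$. Thus $m^{-1}N'm$ is a subgroup of $V(\cO N)$ of order $|N|$. By Theorem \ref{weiss}(b), we can multiply $m$ by an element of $V(\cO N)$ so that $m^{-1}N'm=N$. Then for every $s\in\Sigma$ the unit $m^{-1}sm\,g_s^{-1}\in V(\cO N)$ normalizes $N$. By (\ref{normalizer}) it lies in $N\cdot U(N)$. Hence $m^{-1}\Sigma m\subset W(P,N)$.\fin

\proofof{Proposition \ref{control}} (a) Let $F\le W(P,N)$ be finite. The group $FN$ is also finite, so it is conjugate to a subgroup of $P$ by Theorem \ref{weiss}(b). By Lemma \ref{coleman} there is $v\in V(\cO N)$ with $v^{-1}FNv\subset P$. Then $v^{-1}Nv\subset P\cap\cO N=N$. By (\ref{normalizer}), $v=cn$ with $c\in\cK(N)$ and $n\in N$. So $c^{-1}Fc\subset P$.

(b) Write the two homomorphisms as $\tau(s)=\psi(s)c_s$ and $\tau'(s)=\psi'(s)c'_s$, with group parts $\psi,\psi'$. By Lemma \ref{coleman}, after conjugating $\tau$ by an element of $P$ we have $v^{-1}\tau v=\tau'$ for some $v\in V(\cO N)$. Since $c_s$ commutes with $\cO N$,
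\[ v^{-1}\psi(s)v=\psi'(s)\,c_s'c_s^{-1}. \]
These elements form a finite subgroup of $W(P,N)$. By (a) there is $c\in\cK(N)$ which conjugates this subgroup into $P$. Comparing group parts gives $(vc)^{-1}\psi\,(vc)=\psi'$. By Lemma \ref{coleman} for the trivial normal subgroup, $n^{-1}\psi n=\psi'$ for some $n$ in the support of $vc$, so $n\in N$. Then
\[ (nc^{-1})^{-1}\,\tau(s)\,(nc^{-1})=c\,\psi'(s)\,c^{-1}c_s=v^{-1}\psi(s)v\,c_s=\tau'(s), \]
and $nc^{-1}\in W(P,N)$.\fin

For the last proof we need to know that the absolute value of the determinant of a unit depends only on the behaviour of the representation on the torsion subgroup.

\begin{lem}\label{det}
Let $u$ be a unit of $\C G_0$ and let $e$ be a primitive idempotent of $\C T_0\cap Z(\C G_0)$. There is a number $b_e>0$ such that $|\det\chi(u)|=b_e^{\dim\chi}$ for every finite dimensional unitary representation $\chi$ of $G_0$ with $\chi(e)=1$.
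\end{lem}

\proof The element $e$ is the sum of a $G_0$-orbit of block idempotents of $\C T_0$. So it is a sum of $d$ orthogonal self-adjoint primitive idempotents of $\C T_0$, all conjugate under units of $\C G_0$ to one of them, say $\eta$. Thus $e\C G_0\cong M_d(R)$ with $R=\eta\,\C G_0\,\eta$.

The ring $R$ is graded by $G_0/T_0$. Its component of degree $gT_0$ has dimension $1$ if $g$ fixes the block of $\eta$, and is zero otherwise. For a homogeneous $y\neq0$, both $y^*y$ and $yy^*$ are positive multiples of $\eta$. So $R$ is a twisted group algebra of a subgroup of $G_0/T_0$, with a basis of unitary elements. This subgroup is poly-(infinite cyclic). Hence $R$ arises from $\C$ by a finite sequence of skew Laurent extensions.

We use the following consequence of the theorem of Farrell and Hsiang \cite{FH}. Let $B$ be a regular noetherian ring such that $K_0(B)$ is generated by $[B]$. Then a skew Laurent extension $B_\alpha[t,t^{-1}]$ has the same two properties, and its $K_1$ is generated by the image of $K_1(B)$ and the class of $t$. By induction, the class of $eu$ in $K_1(e\C G_0)\cong K_1(R)$ is that of $ay$, with $a\in\C^\times$ and $y\in R$ unitary. As $\chi(\eta)$ has rank $(\dim\chi)/d$, we can take $b_e=|a|^{1/d}$.\fin

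\proofof{Proposition \ref{powers}} Note that $s\in H\cap\Z H_1=H_1$, and that $s$ is a unit of $\Z G_0$. Let $A$ be the $\C$-span of the image of $H_1$ in $\C\bar G_2$, and let $J$ be its radical. Then $\C\bar G_1\subset A$.

In each simple factor $M_l(\C)$ of $A/J$, the image $\tilde H$ of $H_1$ is an irreducible nilpotent linear group. A commutator of an element of its second centre with any element of $\tilde H$ is a scalar of determinant $1$. So the centre of the nilpotent group $\tilde H/Z(\tilde H)$ has exponent dividing $l$, and $\tilde H/Z(\tilde H)$ has finite exponent. It follows that some power $z=\bar s^{\,n}$ is central modulo $J$. For $g\in\bar G_1$, the element $zg-gz$ lies in $J\cap\C\bar G_1$. This is a nilpotent ideal of a semisimple algebra, hence zero. So $z$ is central in $\Z\bar G_1$.

In particular $z$ is a central unit of $\Z\bar G_0$. Let $\chi$ be an irreducible unitary representation of $\bar G_0$, and let $e$ be the unique idempotent as in Lemma \ref{det} with $\chi(e)=1$. By that lemma, applied to $u=s$, the scalar $\chi(z)$ has absolute value $b_e^{\,n}$. Writing $*$ for the standard involution, we get
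\[ zz^*=\sum_e b_e^{\,2n}\,\bar e\ \in\ \C\bar T_0. \]
The central unit $v=z(z^*)^{-1}$ of $\Z\bar G_0$ satisfies $vv^*=1$. So the squares of its coefficients have sum $1$, and since $\epsilon(v)=1$, it is an element of $\bar G_0$. Now $z^2=v\,zz^*$, and hence $z^{2|\bar G_0|}=(zz^*)^{|\bar G_0|}$ lies in $\Z\bar T_0$.\fin

\end{document}
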